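\documentclass[11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\GW}{{\rm GW}}
\newcommand{\Ob}{{\rm Ob}}
\DeclareMathOperator{\mult}{mult}
\newcommand{\Mbar}{\overline M_0}
\newcommand{\kc}{{\mathcal C}}
\newcommand{\kg}{{\mathcal G}}
\newcommand{\kl}{{\mathcal L}}
\newcommand{\kn}{{\mathcal N}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kq}{{\mathcal Q}}
\newcommand{\ks}{{\mathcal S}}
\newcommand{\kt}{{\mathcal T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\cong}{\simeq}

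\begin{document}

\title[Non-vanishing of genus zero virtual cycles]{Non-vanishing of genus zero
virtual cycles on Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} \noindent
We prove that every smooth projective Calabi--Yau threefold with finite
fundamental group and $b_2\ge2$ has a nonzero genus zero Gromov--Witten
invariant. Thus, when $b_2\ge2$, the quantum product equals the cup product
exactly when the fundamental group is infinite. This answers a question of
Cecotti in that range, and produces nonzero virtual cycles on moduli spaces
of one-dimensional sheaves and of stable pairs. For threefolds of Euler number
zero the proof uses the recently announced generalised abundance theorem.
\end{abstract}

\maketitle

\section{Introduction}

Huybrechts and Thomas \cite{HT} used the Atiyah class to put
deformation-invariant virtual cycles on moduli spaces of complexes on a
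threefold. Their main application is to the stable pairs of \cite{PT}, and so
to counting curves. On a Calabi--Yau threefold $X$ the basic curve counts are
the genus zero Gopakumar--Vafa invariants $n_\beta$, defined by
$$
\GW_\beta:=\deg\,[\Mbar(X,\beta)]^{vir}\ =\ \sum_{d|\beta}d^{-3}\,n_{\beta/d}.
$$
They determine the quantum product of $X$ and the poles of its stable pairs
series. They are also the degrees of the virtual cycles of \cite{HT} on moduli
spaces of one-dimensional sheaves (see Section \ref{sheaves}).

Nothing in the construction of a virtual cycle prevents it from being zero.
All the $n_\beta$ vanish when $\pi_1(X)$ is infinite, although $X$ may then
contain many rational curves, as the product of a K3 surface and an elliptic
curve does. Cecotti \cite[Question 3]{Ce} asked whether this is the only case
in which they all vanish. A positive answer is also predicted by the
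genericity principle of Palti, Vafa and Weigand \cite{PVW}. We give one
whenever $b_2\ge2$.
\medskip

\noindent{\bf Theorem} {\it Let $X$ be a smooth complex projective threefold
with $\omega_X\cong\ko_X$ and $b_2(X)\ge2$. Then $n_\beta=0$ for all $\beta$
if and only if $\pi_1(X)$ is infinite.}
\medskip

In particular, if $\pi_1(X)$ is finite then every almost complex structure
tamed by a K\"ahler form on $X$ admits a non-constant holomorphic sphere.

Earlier work has mostly addressed the weaker question of whether $X$ contains
a rational curve. Wilson's method \cite{Wi1} is to look for contractions on
the boundary of the nef cone. It gives rational curves when $b_2\ge14$
\cite{HBW}, and in most cases in which that boundary is known to contain a
rational ray \cite{Og, DF, LS}. Wilson also computed the Gromov--Witten
invariants of primitive birational contractions with one-dimensional fibres
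\cite{Wi2}.

We follow the same strategy, but have to exclude cancellation in the virtual
counts. In Section \ref{sect:bir} we show that any extremal birational
contraction of a very general deformation of $X$ contracts a class with
nonzero invariant. For a genus one fibration $f\colon X\to S$ with
one-dimensional fibres, and an ample divisor $H$ of degree $r$ on them, we use
the identity
\begin{equation}\label{sumrule}
\sum_{f_*\beta=0,\ H\cdot\beta\le r}n_\beta\ =\ 60\,K_S^2.
\end{equation}
Physicists know this as the cancellation of gravitational anomalies; see
\cite[(2.38)]{PS}, and \cite{GM} for related Euler characteristic formulae. We
need it for arbitrary singular fibres and for singular $S$, so Section
\ref{sect:ell} contains a proof. Finally, in Section \ref{sect:appl} we show
that if $X$ has finite fundamental group and no birational contraction, then
it has a genus one fibration with $K_S^2\ne0$.

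The case $b_2=1$ of Cecotti's question remains open, and these methods say
nothing about it. We also point out that, when the Euler number $e(X)$ is
zero, one step relies on the preprint \cite{OA}. Section \ref{abund} shows
that it is not needed when $e(X)\ne0$.
\medskip

{\bf Notation.} We work over $\CC$, and $X$ always denotes a smooth projective
threefold with $\omega_X\cong\ko_X$. We write $c_2$ for $c_2(X)$. Curve
classes are nonzero elements of $H_2(X,\ZZ)/{\rm torsion}$, and invariants are
summed over their integral lifts. By $\Mbar$ we mean the space of unpointed
stable maps of genus zero. Note that all $n_\beta$ vanish if and only if all
$\GW_\beta$ do.

A fibration is a surjective morphism with connected fibres onto a normal
variety of smaller dimension. If $\pi_1(X)$ is finite then
$h^1(\ko_X)=h^2(\ko_X)=0$, so $b_2(X)$ is the Picard number and all small
deformations of $X$ are projective.

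\section{Birational contractions}\label{sect:bir}

Throughout this section we assume that $\pi_1(X)$ is finite and that
\begin{equation}\label{general}
H^3(X,\QQ)\cap(H^{2,1}\oplus H^{1,2})=0.
\end{equation}
Condition \eqref{general} holds for a very general fibre $X_t$ of the (smooth)
Kuranishi family. Indeed, suppose a rational class is orthogonal to
$H^{3,0}(X_t)$ for all $t$. Differentiating shows that it is orthogonal to
$H^{3,0}\oplus H^{2,1}$, and being real it is then zero.

\begin{thm}\label{bir}
If $X$ contains an effective divisor which is not nef, then $\GW_\beta\ne0$
for some $\beta$.
\end{thm}

Given such a divisor $D$, the contraction theorem for $(X,\epsilon D)$ yields
a birational contraction $\varphi\colon X\to\bar X$ of an extremal ray, with
$R^i\varphi_*\ko_X=0$ for $i>0$. Let $\beta$ be the smallest class on this ray
which is represented by a rational curve, and put $M=\Mbar(X,\beta)$. Every
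point of $M$ is a map from $\PP^1$ which is birational onto a curve in a fibre
of $\varphi$.

If $M$ is finite then it has the expected dimension, and $\GW_\beta>0$ is its
length. So the difficulty lies with curves that move.

\subsection{One-parameter families}

\begin{lem}\label{family}
Suppose that every point of $M$ is an embedding whose normal bundle has
$h^0\le2$. Suppose also that $M$ has exactly one irreducible component
$\Gamma$ of positive dimension, that $\Gamma$ is a rational curve, and that
$M$ is generically reduced along $\Gamma$. Let $h\colon P\to X$ be the
universal map over the normalisation of $\Gamma$.

If $\GW_\beta=0$, then $h$ is an immersion and $M$ has an isolated point.
\end{lem}

\begin{proof}
Let $\pi$ be the projection from the universal curve and $\kn$ its normal
bundle. The obstruction theory $(R\pi_*\kn)^\vee$ is symmetric, because
$\Lambda^2\kn\cong\omega_\pi$. So $\GW_\beta$ is the Euler characteristic of
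$M$ weighted by the Behrend function $\nu$ \cite{Be}. This function is $-1$ at
the points of $\Gamma$ where $M$ is smooth, and is the length at an isolated
point.

Let $p\in\Gamma$ be a singular point of $M$. Near $p$ we may identify $M$ with
the deformation space of the structure sheaf of the curve. By
\cite[Thm.\ 5.4]{JS} it is the critical locus of a function $W$ on
$(\CC^2,0)$ vanishing to order at least three. Then $\nu(p)=1-\chi_p$, where
$\chi_p$ is the Euler characteristic of the Milnor fibre \cite{Be}. Factor
$W=\prod f_i^{m_i}$ into branches. We have $m_i=2$ for the $b_p\ge1$ branches
of $\Gamma$, and $m_i=1$ for the others. A'Campo's formula \cite{AC}, applied
to $W$ and to each $f_i$ on a common embedded resolution, gives
$$
\chi_p=\sum_im_i\Big(1-\mu(f_i)-\sum_{j\ne i}(f_i\cdot f_j)\Big),
$$
where $\mu$ is the Milnor number. Since $W$ is not a power of a single smooth
branch, every summand is $\le0$. They all vanish only if $W$ has exactly two
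branches, smooth and transverse. Now
$$
\GW_\beta=-2+\sum_p\,(b_p+1-\chi_p)+l,
$$
where $l$ is the total length of the isolated points, and each term of the sum
is at least $2$.

Suppose that $\GW_\beta=0$ and that there is a singular point $p$. Then it is
the only one, and $b_p=1$, $\chi_p=0$. Hence $W=xy^2$ in suitable coordinates,
and $\Gamma\cong\PP^1$. On $\Gamma$, the sheaf
$R^1\pi_*\kn\cong\Omega_M|_\Gamma$ is an extension of $\Omega_\Gamma$ by a
torsion sheaf of length one, and $\pi_*\kn$ is its dual $T_\Gamma$. So
$R\pi_*\kn$ has degree $2-(-1)=3$. But by Grothendieck--Riemann--Roch this
degree is $-c_2\cdot E$, where $E=h_*[P]$, and
$c_2\cdot E=12\chi(\ko_X(E))-2E^3$ is even.

Therefore $\GW_\beta=0$ implies that $M$ is smooth along $\Gamma$ and $l=2$.
The curves in $\Gamma$ then have normal bundle $\ko\oplus\ko(-2)$, whose
nonzero sections vanish nowhere. So $h$ is an immersion.
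\end{proof}

\subsection{Proof for one-dimensional fibres}
This case can also be deduced from \cite{Wi2}. Let $\ell$ be an integral curve
in a fibre of $\varphi$, with ideal $I_\ell$. Since $R^1\varphi_*\ko_X=0$ and
$R^2\varphi_*$ vanishes on coherent sheaves, we have
$H^1(\ko_X/I_\ell^j)=0$ for all $j$. Thus $\ell\cong\PP^1$ and
$H^1(I_\ell/I_\ell^2)=0$. The normal bundle has degree $-2$, so it has
$h^0\le2$.

We may assume that $M$ is infinite. Then the exceptional locus of $\varphi$ is
a prime divisor $E$ mapping onto a curve, along which $\bar X$ generically has
transverse Du Val singularities. The components of the general fibre have
normal bundle $\ko\oplus\ko(-2)$, and are permuted transitively by monodromy
because $E$ is irreducible. So $M$ has a single component $\Gamma$ of positive
dimension, and it is a generically reduced curve.

The map $\varphi$ is semismall. By the decomposition theorem \cite{dCM},
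$H^1(\widetilde\Gamma,\QQ)(-1)$ is a sub-Hodge structure of $H^3(X,\QQ)$,
where $\widetilde\Gamma$ is the normalisation. So $\Gamma$ is rational, by
\eqref{general}. The curves in $\Gamma$ cover $E$, and therefore include every
component of every fibre in $E$. Thus $M$ has no isolated points, and
$\GW_\beta\ne0$ by Lemma \ref{family}.

\subsection{Proof for del Pezzo divisors}
It remains to treat the case in which $\varphi$ contracts a prime divisor $E$
to a point (compare \cite[Sect.\ 5]{Gr}). Then $E$ is Gorenstein and
$\ko_E(1):=\ko_E(-E)\cong\omega_E^{-1}$ is ample, of degree $k=E^3$. The class
of a curve in $E$ is determined by its degree.

We use the classification of such surfaces, due to Hidaka and Watanabe
\cite{HW} when $E$ is normal, and to Reid
\cite[Thms.\ 1.1, 1.5 and Cor.\ 4.10]{Re} otherwise. For $k=1,2,3$ the ring
$R=\bigoplus_m H^0(\ko_E(m))$ is that of a hypersurface of degree $d=6,4,3$ in
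$$
\PP\ =\ \PP(1,1,2,3),\quad\PP(1,1,1,2),\quad\PP^3
$$
respectively. For $k\ge4$ the bundle $\ko_E(1)$ embeds $E$ in $\PP^k$. The
image cannot be a cone, as the vertex would have embedding dimension $k$. So
either $E$ has Du Val singularities, or it is the projection of a Veronese
surface or of a smooth rational normal scroll. In the latter cases the centre
of projection is a point in the plane of a reduced conic $Q$ on the surface.
The projection maps $Q$ two-to-one onto a line and is an isomorphism
elsewhere.
\smallskip

(i) \emph{Du Val singularities, $k\ge4$.} If $E=\PP^2$ then $M=\PP^2$ and
$\GW_\beta=3$. If $E=\PP^1\times\PP^1$ then $M=\PP^1\sqcup\PP^1$ and
$\GW_\beta=-4$. The quadric cone is treated in (iv). In all other cases the
minimal resolution contains $(-1)$-curves. There are finitely many, and their
images are the lines on $E$. So $M$ is finite.
\smallskip

(ii) \emph{Non-normal, $k\ge4$.} A projected Veronese surface contains only
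one line, so $M$ is finite. On a projected scroll, the lines are the images of
the rulings and the double line. Sections of $\ko_E(1)$ lift by
Kawamata--Viehweg vanishing, so a neighbourhood of $E$ in $X$ embeds in some
$\PP^k\times\CC^n$. The normal bundle of a line in $X$ is thus a subbundle of
$\ko(1)^{k-1}\oplus\ko^n$ of degree $-2$, and has $h^0\le2$.

The map $h$ of Lemma \ref{family} is the projection itself. It fails to be an
immersion exactly at those points of $Q$ whose embedded tangent space to $Q$
contains the centre. These are two points if $Q$ is smooth, and the node
otherwise. The general ruling misses them, so its normal bundle is
$\ko\oplus\ko(-2)$ and $M$ is generically reduced along $\Gamma$. As $h$ is
not an immersion, Lemma \ref{family} gives $\GW_\beta\ne0$.
\smallskip

(iii) \emph{Degree $k\le3$.} By vanishing again, $R$ is the graded ring of the
filtration of $\ko_{\bar X}$ by the ideals $\varphi_*\ko_X(-mE)$. Lifting its
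generators and its relation exhibits the singularity as a hypersurface
$G_d+G_{d+1}+\ldots=0$ in $\CC^4$, with $G_i$ of weight $i$, and $X$ as its
weighted blow-up. So near $E$ we can describe $X$ as the hypersurface
\begin{equation}\label{local}
G_d+uG_{d+1}+u^2G_{d+2}+\ldots=0
\end{equation}
in the total space of $\ko_\PP(-1)$, with fibre coordinate $u$. Here
$E=\{u=0\}$ misses the singular points of $\PP$. The space of degree one
stable maps and its virtual cycle depend only on a finite order neighbourhood
of $E$, so we may take \eqref{local} to be a polynomial.

Replace $G_d$ by $G_d+tG'$, with $G'$ general of weight $d$. For small $t$
this defines a threefold $X_t$ which is smooth, with trivial canonical bundle,
near $E_t=\{u=0\}$. Curves in $E_t$ meet $E_t$ negatively, so cannot move off
it. The corresponding spaces of degree one stable maps are thus proper over
the $t$-disc, and their virtual counts do not depend on $t$. For general $t$
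the surface $E_t$ is a smooth del Pezzo surface of degree $k$. Its rational
curves of degree one form a finite, nonempty set, so the count is positive.
\smallskip

(iv) \emph{The quadric cone.} Here $\ko_E(1)$ is the square of the hyperplane
bundle. Since $R^i\varphi_*\ko_X=0$ for $i>0$, this extends to a square root
of $\ko_X(-E)$ on an analytic neighbourhood of $E$. Arguing as in (iii) with
its powers, we describe $X$ near $E$ as a hypersurface $G_2+uG_4+\ldots=0$ in
the total space of $\ko_{\PP^3}(-2)$. Deforming $G_2$ to a smooth quadric and
using (i) gives $\GW_\beta=-4$.
\smallskip

This proves Theorem \ref{bir}. \hfill$\square$

\section{Genus one fibrations}\label{sect:ell}

We will obtain \eqref{sumrule} by pulling back an identity between cycles of
codimension two on a stack of curves. The main point is that only the mildest
singular curves occur in that codimension.

\subsection{Deformations of fibres}

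\begin{definition}
A projective curve $C$ is \emph{admissible} if $h^0(\ko_C)=1$,
$\omega_C\cong\ko_C$, and $C$ is a fibre of a proper flat map from a complex
manifold of dimension three to one of dimension two.
\end{definition}

Let $g\colon Y\to(B,0)$ be a deformation of an admissible curve $C$ over a
smooth germ, with $Y$ normal, and let $I$ be the ideal of $C$. We regard $Y$
as a germ along $C$, so that $H^2$ of any coherent sheaf vanishes. Fix
coordinates on $B$. For a nonzero linear form $s$ in these coordinates,
\begin{equation}\label{arc}
ds\notin I\,\Omega_{Y,p}\quad\text{at every smooth point $p$ of $Y$ on $C$.}
\end{equation}
To see this, complete $s$ to a coordinate system and choose an arc through $p$
on which the other coordinates vanish but $s$ does not. Along it $I$ is
generated by $s$, and $ds$ vanishes to lower order than $s$.

\begin{lem}\label{lift}
Let $\kt\subset T_Y$ be a coherent subsheaf such that no nonzero linear form
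$s$ satisfies $ds(\kt)\subset I$. Then the cokernel $\kq$ of $\kt\to g^*T_B$
has $H^1(\kq)=0$. Any first order deformation of $Y$ can be altered by an
element of $H^1(\kt)$ so that $g$ extends to it.
\end{lem}

\begin{proof}
By Serre duality $H^1(\kq|_C)$ is dual to
$$
\Hom(\kq,\ko_C)\ \subset\ \Hom(g^*T_B,\ko_C)=T_0^*B.
$$
This subspace consists of the forms with $ds(\kt)\subset I$, so is zero. Base
change in top degree and the Nakayama Lemma give $H^1(\kq)=0$. Hence
$H^1(\kt)$ surjects onto $H^1(g^*T_B)$, which contains the obstruction to
extending $g$.
\end{proof}

Take $Y$ to be a smooth threefold and $\kt=T_Y$. Then $\kq|_C$ is the sheaf
$T^1_C$ of first order deformations of the singularities of $C$, and so
$H^1(T^1_C)=0$ by \eqref{arc}. As $C$ is a local complete intersection curve,
this is its obstruction space. Therefore the base $V$ of a versal deformation
of $C$ is smooth.

The total space of a deformation of $C$ over a smooth base is smooth if and
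only if the image of its Kodaira--Spencer map generates $T^1_C$. So the versal
family has smooth total space. The same holds for the family induced by a
general map $\psi\colon(\CC^2,0)\to(V,0)$, and by its small translates. In
particular admissibility is an open condition, and the general fibre over $V$
is smooth.

\subsection{Non-reduced fibres}

\begin{prop}\label{codim}
Outside a closed subset of $V$ of codimension at least three, the fibres are
smooth or of Kodaira type ${\rm I}_1$, ${\rm II}$ or ${\rm I}_2$.
\end{prop}

\begin{proof}
A singular reduced admissible curve is a cycle of rational curves, or a union
of $m$ rational curves through an elliptic $m$-fold point
\cite[Lem.\ 3.3]{Sm}. These curves have no moduli. By versality, each type
occurs in codimension equal to its total Tjurina number, and this is at least
three except for ${\rm I}_1$, ${\rm II}$ and ${\rm I}_2$.

So suppose that the locus of non-reduced fibres has a component $Z$ of
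codimension at most two. By openness of versality we may assume that $0$ is a
general point of $Z$. Then $Z$ is smooth, and the normalisations of the
components of $C_{\rm red}$ deform along $Z$, together with the points lying
over the singularities of $C_{\rm red}$. Choose $\psi\colon B=(\CC^2,0)\to V$
transverse to $Z$, and such that the induced threefold $Y$ is smooth.
\smallskip

\emph{Step 1.} Let $A\subset C_{\rm red}$ be a connected union of components,
with ideal $I_A$, such that
\begin{equation}\label{star}
I_A\,ds\not\subset I\,\Omega_Y\quad\text{for every nonzero linear form }s.
\end{equation}
We claim that $A$ is smooth and that its normal bundle has $H^1=0$.

Let $P$ be the normalisation of $A$, or the nodal curve obtained from it by
gluing two points with the same image. Let $h\colon P\to Y$ be the natural map
and $\kn$ the cokernel of $T_P\to h^*T_Y$. Take any $\theta\in H^1(T_Y)$. By
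Lemma \ref{lift} with $\kt=I_AT_Y$, we can assume without changing
$h^*\theta$ that $g$ extends. By versality the deformation is then induced by
a first order deformation of $\psi$. This still meets $Z$, by transversality.
So $h$ extends, on a locally trivial deformation of $P$. In other words
$h^*\theta$ maps to zero in $H^1(\kn)$.

But $H^1(T_Y)\to H^1(h^*T_Y)$ is onto, since $T_Y\to h_*h^*T_Y$ has finite
cokernel. Therefore $H^1(\kn)=0$. If $P$ has $\delta$ nodes, then
$\chi(h^*T_Y)=3\chi(\ko_P)$ and $\chi(T_P)=3\chi(\ko_P)+\delta$, so that
$h^0(\kn)=-\delta$. Thus $\delta=0$ and $\kn$ has no torsion. That is, the
normalisation of $A$ is injective and immersive, which proves the claim.
\smallskip

\emph{Step 2: $C$ has at most two components.} By \eqref{arc}, condition
\eqref{star} holds whenever $A\ne C_{\rm red}$. If $C$ had three or more
components, we could take $A$ to be the union of two that meet, contradicting
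Step 1.
\smallskip

\emph{Step 3: $C$ has embedding dimension at most two at the general point of
each component.} Suppose this fails for some component. We first check
\eqref{star} for $A=C_{\rm red}$. Let $s$ violate it, and complete $s$ to
coordinates $s,t$. Restrict to a surface germ transverse to the component at a
general point, with maximal ideal $\mathfrak m=(x,y)$. There
$$
s,t\in\mathfrak m^2\quad\text{and}\quad\mathfrak mJ\subset(s,t),
\quad\text{where }J=(\partial_xs,\partial_ys).
$$
In $\CC\{x,y\}/(t)$ the element $s$ is not a zero divisor, and
$\mathfrak mJ=s\,\mathfrak a$ for some ideal $\mathfrak a$. On the
normalisation of a branch of this curve, the chain rule shows that the order
of $\mathfrak mJ$ is at most that of $s$. So $\mathfrak a=(1)$. Then
$\mathfrak m$ is invertible on the curve, contradicting $t\in\mathfrak m^2$.

By Step 1, $A=C_{\rm red}$ is smooth. If it is rational, its normal bundle is
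$\ko(-1)^{2}$. Then $H^1(\ko_Y/I_A^j)=0$ for all $j$, whereas
$H^1(\ko_C)\ne0$. If it is not rational, then
$\Hom(\ko_A,\ko_C)\cong H^0(\omega_A)\ne0$. Since $h^0(\ko_C)=1$ this forces
$C=A$, whereas $C$ is not reduced.
\smallskip

\emph{Step 4.} Let $B_0\subset B$ be a general line through $0$. By Step 3 the
surface $Y_0=g^{-1}(B_0)$ has isolated hypersurface singularities. Since
$H^2(T_{Y_0})=0$, any collection of first order deformations of these
singularities comes from a deformation of $Y_0$. By \eqref{arc} and Lemma
\ref{lift} with $\kt=T_{Y_0}$, it comes from a deformation of $\psi|_{B_0}$.

So we can deform $\psi|_{B_0}$ to a submersion $B_0\times U\to V$, with $U$
smooth, such that the induced surfaces $Y_u$, $u\in U$, give a simultaneous
versal deformation of the singularities of $Y_0$. Outside a subset of $U$ of
codimension two, $Y_u$ has at most one singular point, which is a node. The
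preimage of $Z$ in $B_0\times U$ is finite over $U$, so its image in $U$ has
codimension at most one. Hence some $Y_u$ with at most a node has a fibre $C'$
lying over a point of $Z$.

The minimal resolution of $Y_u$ has trivial canonical bundle. So $C'$ pulls
back to a Kodaira fibre which is neither reduced nor multiple, and such a
fibre has at least five components. Thus $C'$ has at least four. But it has as
many components as $C$, contradicting Step 2.
\end{proof}

\subsection{The universal identity}
Let $\kg$ be an open substack of finite type in the stack of admissible curves
with an ample line bundle of degree $r$. It is a smooth quotient stack, and
its universal curve $\kc\to\kg$ has smooth total space. We use the Chow groups
of \cite{EG}, with rational coefficients. Let $\lambda$ be the first Chern
class of the line bundle with fibre $H^0(\omega_C)$.

As $\kc$ is smooth, the stack of genus zero stable maps of degree $k$ into its
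fibres has a virtual cycle, of dimension $\dim\kg-2$. Pushing it forward gives
a class $[\GW_k]\in{\rm CH}^2(\kg)$. Define $[n_k]$ by
$[\GW_k]=\sum_{d|k}d^{-3}[n_{k/d}]$.

\begin{prop}\label{universal}
In ${\rm CH}^2(\kg)$ we have $\sum_{k=1}^r[n_k]=60\lambda^2$.
\end{prop}

\begin{proof}
By Proposition \ref{codim} and excision we may assume that all singular fibres
are of type ${\rm I}_1$, ${\rm II}$ or ${\rm I}_2$. Let $\Lambda\subset\kg$ be
the locus of type ${\rm I}_2$. A stable map of degree at most $r$ either
covers one component of an ${\rm I}_2$ fibre, or is birational onto a whole
singular fibre.

Over a surface transverse to $\Lambda$, the two nodes of an ${\rm I}_2$ fibre
have local equations $xy=s$ and $xy=t$. So each component has normal bundle
$\ko(-1)^2$. By the Aspinwall--Morrison formula \cite{Vo}, the maps of the
first kind contribute $2[\Lambda]$ to $\sum_k[n_k]$.

The maps of the second kind are obtained by normalising one singular point of
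a fibre. These points form the critical locus $\Sigma\subset\kc$, which is
smooth, and $p\colon\Sigma\to\kg$ is the normalisation of the discriminant.
Blowing up the tautological section of $\kc\times_\kg\Sigma$ gives a family of
stable maps
$$
\pi\colon P\to\Sigma,\qquad h\colon P\to\kc.
$$
Let $\kappa\subset\Sigma$ be the divisor of cusps. Near it, up to a smooth
factor, $\kc$ is $y^2=x^3+ax+b$, and
\begin{equation}\label{cusp}
a=-3\alpha^2,\quad b=2\alpha^3,\quad x=w^2-2\alpha,\quad y=w(w^2-3\alpha),
\end{equation}
where $\alpha$ is a coordinate on $\Sigma$ and $w$ one on the fibres of $\pi$.

The cokernel of $T_\kc\to T_\kg\otimes\ko_\kc$ is a line bundle $\kl$ on
$\Sigma$. The normal sheaf $\kn$ of the family of maps sits in an exact
sequence
$$
0\to\kn\to T_\kg\otimes\ko_P\to\kq\to0,
$$
where $\kq$ is $h^*\kl$ near the normalised point and is zero elsewhere. (As
usual, tangent sheaves are taken on a smooth atlas of $\kg$.) Thus $\kq$ is a
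line bundle on the subscheme cut out by the Jacobian ideal. In the coordinates
\eqref{cusp} this ideal is $(w^2-3\alpha)\cdot(w,\alpha)$. So the subscheme is
a double cover of $\Sigma$ branched along $\kappa$, with an embedded component
of length one over $\kappa$. Therefore
$$
c_1(\pi_*\kq)=2c_1(\kl)-\tfrac12\kappa+\kappa.
$$

The obstruction space at a point of $\Sigma$ is the cokernel of the map from
$T_\kg$ to the fibre of $\pi_*\kq$. At a node this map has rank one, with
target $\CC^2$. At a cusp its image is spanned by $1$ and $w^2$ in
$\CC[w]/w^3$. So the obstruction space always has dimension one, and the
tangent space has dimension $\dim\Sigma$. Hence the stack of these maps is
smooth and isomorphic to $\Sigma$. Its virtual cycle is the first Chern class
of an obstruction line bundle, which sits in
$$
0\to T_\Sigma\to p^*T_\kg\to\pi_*\kq\to\Ob\to0.
$$

By \eqref{cusp}, the cokernel of $T_\Sigma\to p^*T_\kg$ is an extension of
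$\kl$ by a torsion sheaf of length one along $\kappa$. The discriminant has
class $12\lambda$ and conductor $p^{-1}(\Lambda)+2\kappa$, so adjunction gives
$$
c_1(\kl)+\kappa\ =\ c_1(p^*T_\kg)-c_1(T_\Sigma)\ =\
12\lambda-p^{-1}(\Lambda)-2\kappa.
$$
Combining these formulae,
$$
c_1(\Ob)\ =\ c_1(\kl)-\tfrac12\kappa\ =\
12\lambda-p^{-1}(\Lambda)-\tfrac72\kappa.
$$
The Weierstrass coefficients $a,b$ are sections of bundles of classes
$4\lambda$ and $6\lambda$. They extend across $\Lambda$ without vanishing
there, and cut out the cuspidal locus transversally. So
$p_*\kappa=24\lambda^2$, and
$$
p_*c_1(\Ob)=144\lambda^2-2[\Lambda]-84\lambda^2=60\lambda^2-2[\Lambda].
$$
Adding the contribution $2[\Lambda]$ gives the result.
\end{proof}

\subsection{Calabi--Yau threefolds}

\begin{cor}\label{ell}
Let $f\colon X\to S$ be a fibration onto a surface, all of whose fibres are
one-dimensional. Then $S$ has quotient singularities, \eqref{sumrule} holds,
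and
\begin{equation}\label{c2}
c_2\cdot f^*A=-12\,K_S\cdot A
\end{equation}
for all divisors $A$ on $S$. If $\pi_1(X)$ is finite then $K_S$ is not nef.
\end{cor}

\begin{proof}
By the canonical bundle formula, $S$ has log terminal, hence quotient,
singularities \cite{Na}. Let $\ks$ be the smooth orbifold with coarse space
$S$ and trivial stabilisers over its smooth locus. For a chart $B\to\ks$, the
normalisation $Y$ of $X\times_SB$ is \'etale over $X$ in codimension one, and
so everywhere by purity. Thus $f$ lifts to a flat map $X\to\ks$.

The sheaf $R^1g_*\ko_Y\cong R^1g_*\omega_Y\cong\omega_B$ is locally free
\cite[Prop.\ 7.6]{Ko}, where $g$ is the map $Y\to B$. By base change the
fibres have $h^0(\ko)=1$, so they are admissible. Together with $H$ they
define a map $\ks\to\kg$, under which $\lambda$ pulls back to $-K_\ks$.

The stable maps into fibres of $f$ are the base change of those into fibres of
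$\kc$. The relative cotangent complex of $X\to\kc$ is pulled back from
$\ks$, and the domains have genus zero, so the two obstruction theories are
compatible. Hence the virtual cycles pull back \cite[Prop.\ 5.10]{BF}, and
Proposition \ref{universal} gives \eqref{sumrule}.

For a general very ample curve $A$, the surface $f^{-1}(A)$ is a relatively
minimal elliptic surface. Its Euler number is both $c_2\cdot f^*A$ and
$12\lambda\cdot A$, which proves \eqref{c2}.

Finally suppose that $K_S$ is nef. Since $c_2$ is non-negative on nef classes,
\eqref{c2} gives $K_S\equiv0$. The pullback of $\omega_\ks$ is then a
numerically trivial line bundle contained in $\Omega^2_X$. If $\pi_1(X)$ is
finite, it gives a nonzero 2-form on the universal cover, which is impossible.
\end{proof}

\section{Virtual cycles}\label{sect:appl}

\subsection{Seshadri constants}
To find fibrations we compare two estimates for the Seshadri constant
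$\varepsilon(L)$ of an ample line bundle $L$ at a very general point. The
first uses the relation between jets and infinitesimal Okounkov bodies
(see \cite{LM, KL}).

\begin{lem}\label{upper}
We have $c_2\cdot L\le2L^3\big((1+3/\varepsilon(L))^3-1\big)$.
\end{lem}

\begin{proof}
Choose coordinates at a very general point. Assign to each nonzero section of
a power of $L$ the exponent of its lowest monomial in the degree-lexicographic
order. The resulting Okounkov body $\Delta\subset\mathbb R^3$ is convex of
volume $L^3/6$ \cite{LM}, and contains at least $h^0(L)$ lattice points.

For $\varepsilon'<\varepsilon(L)$ and $m\gg0$, the bundle $L^m$ generates jets
of order $\lfloor m\varepsilon'\rfloor$ at the point. So $\Delta$ contains the
standard simplex dilated by $\varepsilon(L)$, and
$[0,1]^3\subset(3/\varepsilon(L))\Delta$. The unit cubes based at the lattice
points of $\Delta$ therefore lie in $(1+3/\varepsilon(L))\Delta$. Now compare
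volumes, using $h^0(L)=L^3/6+c_2\cdot L/12$.
\end{proof}

The second estimate is a variant of an argument of Hwang and Keum \cite{HK}.

\begin{lem}\label{lower}
If every nonzero effective divisor on $X$ is ample, then
$\varepsilon(L)\ge\frac15(L^3)^{1/3}$.
\end{lem}

\begin{proof}
Fix rational numbers $e>\varepsilon(L)$ and $k<(L^3)^{1/3}$. Suppose that
$k>5e$. Choose $m$ large and divisible, so that at each point of $X$ some
divisor in $|mL|$ has multiplicity at least $km$.

By \cite[Thm.\ 1]{EKL}, every ample line bundle on a threefold has
$\varepsilon\ge\frac13$. If $W$ were a surface with $L-(k-2e)W$ effective,
hence nef, we would get $\varepsilon(L)\ge(k-2e)/3>e$. So it suffices to find
such a surface.

Consider an irreducible family of pointed subvarieties $(W_v,x_v)$ whose union
is dense in $X$. Suppose that the general point of $W_v$ lies on a curve $C$
with $L\cdot C<e\mult_{x_v}C$. We claim that for general $v$,
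\begin{equation}\label{diff}
\mult_{W_v}D\ \ge\ \mult_{x_v}D-em\quad\text{for all }D\in|mL|.
\end{equation}
If not, then after a dominant base change there is a family $D_v$ violating
\eqref{diff}. Differentiating it $\mult_{W_v}D_v$ times in the parameter $v$
gives divisors $D'_v\in|mL|$ which do not contain $W_v$, and which have
multiplicity greater than $em$ at $x_v$ \cite[Lem.\ 2.1, Prop.\ 2.3]{EKL}. But
by B\'ezout's theorem such a divisor contains all of the curves $C$. This
proves \eqref{diff}.

Since $e>\varepsilon(L)$, there is a family of pointed integral curves
$(C_v,x_v)$ with $L\cdot C_v<e\mult_{x_v}C_v$, such that $v\mapsto x_v$ is
dominant and generically finite. We shrink it so that it is finite over an
open subset of $X$, and so that \eqref{diff} holds for all $v$. Take a general
$v$ and a divisor $D\in|mL|$ of multiplicity at least $km$ at $x_v$. Applying
\eqref{diff} twice, we see that $D$ has multiplicity at least $(k-2e)m$ along
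every $C_w$ with $x_w\in C_v$. If these curves sweep out a surface we are
done.

Otherwise $C_w=C_v$ whenever $x_w$ is a general point of $C_v$. The $C_v$ are
then the fibres of a rational map $q$ from $X$ to a surface. In particular
$C_v$ is smooth at $x_v$, so $L\cdot C_v<e$. The preimage under $q$ of a
general curve is ample, so it meets the general fibre. It can only do so in
the indeterminacy locus of $q$. Hence the general fibre meets a fixed
irreducible subvariety $Z$ of dimension at most one.

The general fibres cannot all pass through one point, since a divisor in
$|mL|$ of multiplicity $km$ there would contain them all. So $Z$ is a curve,
and the fibres through a general point $z\in Z$ sweep out surfaces which cover
$X$ as $z$ varies. Apply \eqref{diff} to a covering family of their components
$W$, pointed by $z$. It shows that $L-(k-e)W$ is effective, and again we are
done.
\end{proof}

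\begin{cor}\label{fibration}
Suppose that $\pi_1(X)$ is finite, that $b_2(X)\ge2$, and that every effective
divisor on $X$ is nef. Then $X$ has a fibration onto a curve or a surface.
\end{cor}

\begin{proof}
The nef and pseudo-effective cones coincide, so classes on their boundary have
cube zero. Effective nef divisors are semiample by log abundance \cite{KMM}.
So if there is no fibration, every nonzero effective divisor is ample. Lemmas
\ref{upper} and \ref{lower} then give a constant $c$ such that
\begin{equation}\label{bound}
c_2\cdot L\le c\,(L^3)^{2/3}
\end{equation}
for all ample line bundles $L$.

Choose a rational plane in $H^2(X,\mathbb R)$ containing an ample class $H$.
As $X$ is not covered by a torus, Yau's theorem gives $c_2\cdot H>0$. So the
plane contains a class $D$ on the boundary of the nef cone with
$c_2\cdot D>0$. Rational nef classes with $c_2\cdot D>0$ are semiample
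\cite{Wi1, Og}, so the ray of $D$ is irrational. The convergents of its slope
lie alternately on its two sides. Hence there are integral classes
$$
L=aD+bH,\qquad a\to\infty,\quad0<b=O(1/a).
$$
These are ample, with $L^3=O(a)$ and $c_2\cdot L\ge a\,c_2\cdot D$. This
contradicts \eqref{bound}.
\end{proof}

\subsection{Proof of the Theorem}\label{proof}
Suppose first that $\pi_1(X)$ is infinite. By the Beauville--Bogomolov
decomposition, $X$ has a finite \'etale cover $\widetilde X$ which is an
abelian threefold, or the product of a K3 surface and an elliptic curve. The
genus zero invariants of $\widetilde X$ vanish. Stable maps of genus zero
lift, so $\Mbar(X,\beta)$ has a finite \'etale cover by spaces of stable maps
to $\widetilde X$, compatibly with the virtual cycles. So all $\GW_\beta$
vanish.

Now suppose that $\pi_1(X)$ is finite and that all $n_\beta$ vanish. By
deformation invariance we may assume \eqref{general}. Then by Theorem
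\ref{bir} every effective divisor on $X$ is nef. We make two observations.
\smallskip

(a) \emph{If $F$ is the fibre class of a fibration of $X$ onto a curve, then
$X$ has a fibration onto a surface whose general fibre meets $F$ positively.}

Let $H$ be an ample divisor. Since $(H-tF)^3=H^3-3tH^2\cdot F$ is linear in
$t$, the ray $H-tF$, $t\ge0$, leaves the nef cone at a rational class $D$. It
satisfies $D^3=0$ and $D^2\cdot F=H^2\cdot F>0$. This class is semiample (see
Section \ref{abund}), and so defines the required fibration.
\smallskip

(b) \emph{If $f\colon X\to S$ is a fibration onto a surface, then $K_S^2=0$,
the Picard number of $S$ is two, and $S$ has a fibration onto a curve whose
fibre pulls back to a class $F$ with $c_2\cdot F=24$.}

A divisor contracted to a point by $f$ would not be nef, so all fibres are
one-dimensional. By Corollary \ref{ell}, $K_S^2=0$ and $K_S$ is not nef.
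Contract a $K_S$-negative extremal ray. Every curve on $S$ is nef, since its
pullback is, so the contraction is not birational. It is not constant, because
$K_S^2=0$. So it is a $\PP^1$-fibration of relative Picard number one, and
\eqref{c2} gives $c_2\cdot F=24$.
\smallskip

By Corollary \ref{fibration} and (a), $X$ has a fibration onto a surface. Let
$F$ be the class which (b) associates to it. Apply (a) to $F$, and apply (b)
to the resulting fibration. This gives a second fibre class $F'$, with
$c_2\cdot F'=24$. Its general member contains a curve meeting $F$ positively,
so $F\cdot F'\ne0$.

The semiample class $F+F'$ therefore defines a fibration of $X$ onto a surface
$S$, on which $F$ and $F'$ descend to non-proportional nef classes of square
zero. By (b) the Picard number of $S$ is two, so these classes span its cone
of curves. By \eqref{c2}, $-K_S$ is positive on both. Thus $-K_S$ is ample,
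contradicting $K_S^2=0$. \hfill$\square$

\subsection{Sheaves and complexes}\label{sheaves}
Let $N_\beta$ be the degree of the virtual cycle on the moduli space of stable
one-dimensional sheaves of class $\beta$ and Euler characteristic one. Let
$P_{m,\beta}$ be the corresponding degree for the moduli space of stable pairs
of class $\beta$ and Euler characteristic $m$. These are instances of the rank
zero and rank one constructions of \cite[Sect.\ 4]{HT}.

\begin{cor}
Suppose that $\pi_1(X)$ is finite and $b_2(X)\ge2$. Then there is a class
$\beta$ such that $N_\beta\ne0$ and
$$
P_{m,\beta}=(-1)^{m-1}\,m\,N_\beta\quad\text{for all }m\gg0.
$$
Moreover, every almost complex structure tamed by a K\"ahler form on $X$
admits a non-constant holomorphic sphere.
\end{cor}

\begin{proof}
By Pardon's comparison of Gromov--Witten and stable pairs invariants
\cite{Pa}, together with \cite{IP, DIW}, the stable pairs series has
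Gopakumar--Vafa form:
$$
\log\Big(1+\sum_{m,\beta}P_{m,\beta}\,q^mv^\beta\Big)=
\sum_{g,\beta,d}n_{g,\beta}\frac{(-1)^{g-1}}d
\big((-q)^{d/2}-(-q)^{-d/2}\big)^{2g-2}v^{d\beta}.
$$
Here $n_{0,\beta}=n_\beta$, and only finitely many $g$ occur for each $\beta$.
Toda \cite[Sect.\ 6]{To} showed that this form implies the equality
$N_\beta=n_\beta$ conjectured by Katz \cite{Ka}.

Choose $\beta$ of least degree with $n_\beta\ne0$. Then
$\sum_mP_{m,\beta}\,q^m$ is the sum of $n_\beta\,q/(1+q)^2$ and a Laurent
polynomial, which gives the first statement. The second follows from
$\GW_\beta\ne0$, because the algebraic and symplectic invariants agree
\cite{LT}.
\end{proof}

\subsection{The use of abundance}\label{abund}
In step (a) of Section \ref{proof} we needed a nef $\QQ$-divisor $D$ with
$D^3=0$ and $D^2\ne0$ to be semiample. The main theorem of \cite{OA} says that
if $(X,B)$ is a projective klt pair with $K_X+B$ pseudo-effective, and if the
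$\QQ$-Cartier divisors $D$ and $K_X+B+D$ are nef, then $K_X+B+D$ is
numerically equivalent to a semiample divisor. We use only the case in which
$B=0$ and $X$ is a Calabi--Yau threefold.

Older results suffice unless both $c_2\cdot D=0$ and $e(X)=0$. If
$c_2\cdot D>0$ then $D$ is semiample by \cite{Wi1}. If $e(X)\ne0$ we apply a
theorem of Liu and Svaldi \cite{LS} to the universal cover. It says that, on a
simply connected Calabi--Yau threefold of nonzero Euler number, a nef divisor
$D$ of numerical dimension two is semiample provided that no prime divisor $E$
has $E\cdot D\equiv0$. The image in $X$ of such a divisor would be nef and
orthogonal to $D$, which the Hodge index theorem on a hyperplane section
excludes. So for $e(X)\ne0$ the Theorem does not depend on \cite{OA}.

\end{document}
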